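\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\G}{\mathrm{G}}
\newcommand{\Gad}{\mathrm{G}_{\mathrm{ad}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sk}{\mathsf{k}}
\newcommand{\Op}{\mathcal{O}\mathfrak{p}_{\Sigma}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
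\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The holonomy map of opers has dense image}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a representation of a closed surface group of genus at least three into a complex semi-simple Lie group of adjoint type is a limit of holonomy representations of opers if and only if it lifts to the simply connected cover. This is a higher rank counterpart of the theorem of Gallo, Kapovich and Marden on complex projective structures. For simple groups of rank at least two, the moduli space of marked opers is therefore immersed in a component of the character variety as a dense set of measure zero.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be a closed oriented surface of genus $g\geq 2$ with fundamental group $\pi$. A complex projective structure on $\Sigma$ has a holonomy representation $\pi\to\mathrm{PSL}_2(\C)$, and two theorems describe the resulting map from marked projective structures to the character variety. The local theorem, which goes back to Hejhal \cite{Hej75}, says that it is a local bi-holomorphism. The global theorem, due to Gallo, Kapovich and Marden \cite{GKM00}, says that its image consists of the non-elementary representations which lift to $\mathrm{SL}_2(\C)$.

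Now let $\G$ be a simply connected complex semi-simple group with adjoint group $\Gad$. The opers of Beilinson and Drinfeld \cite{BD05} play the role of projective structures for $\Gad$. When $\G=\mathrm{SL}_n(\C)$, they are linear differential equations of order $n$ on a Riemann surface which have no singular points, not even apparent ones. For $\G$ simple, Sanders \cite{San18} extended the local theorem. He showed that the opers on all $\Sigma$-marked Riemann surfaces form a complex manifold $\Op(\Gad)$ of dimension $(g-1)\dim\G+3g-3$, and that the holonomy map
\[
\mathrm{H}:\Op(\Gad)\to\Hom(\pi,\Gad)/\!/\Gad
\]
is a holomorphic immersion into the smooth locus.

This paper concerns the global question of which representations occur. The immersion $\mathrm H$ has codimension $(g-1)(\dim\G-3)$, which is nearly half the dimension of the target when $\G$ is large. One might therefore expect the holonomies of opers to lie in a thin closed set. Our main theorem says that they satisfy no closed condition other than the topological one.

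\begin{theorem}\label{main}
Let $g\geq3$ and let $\Gad$ be a complex semi-simple Lie group of adjoint type. A homomorphism $\pi\to\Gad$ is a limit, in the classical topology, of holonomy representations of $\Sigma$-marked opers if and only if it lifts to $\G$.
\end{theorem}

The approximating opers can be found without degenerating the underlying curve; see Theorem \ref{dense}. We record two immediate consequences. The first combines Theorem \ref{main} with the dimension count above.

\begin{corollary}
Let $g\geq 3$, let $\G$ be simple of rank at least two, and let $\mathcal X_0$ be the component of the character variety formed by the liftable representations. The image of $\mathrm H$ is dense in $\mathcal X_0$ and has measure zero. In particular, it is nowhere locally closed, and $\mathrm H$ is not proper over any non-empty open subset of $\mathcal X_0$. Every Anosov representation in $\mathcal X_0$ is a limit of Anosov holonomies of opers.
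\end{corollary}

The second is the case $\G=\mathrm{SL}_{n_1}(\C)\times\dots\times\mathrm{SL}_{n_k}(\C)$. It has content even when all $n_i=2$.

\begin{corollary}
Let $g\geq3$ and let $\rho_i:\pi\to\mathrm{SL}_{n_i}(\C)$, $1\le i\le k$, be arbitrary homomorphisms. After an arbitrarily small perturbation, they are the monodromies of linear differential equations of orders $n_1,\dots,n_k$, without singular points, on one and the same marked Riemann surface.
\end{corollary}

The closest earlier result is \cite{GKM00}. For $\mathrm{PSL}_2(\C)$ it is stronger than Theorem \ref{main}, since it determines the image itself. In the same setting, Dumas and Kent \cite{DK09} proved that Bers slices are Zariski dense. In higher rank, Lema \cite{Lem26} found explicit neighborhoods of the Fuchsian oper with Anosov holonomy, Acosta \cite{Aco16} studied the divergence of the holonomy along rays of cyclic opers, and Dimakis and Wentworth \cite{DW26} studied the intersection with the real locus. These works concern a fixed Riemann surface. To our knowledge, it was not known for any simple group of rank at least two whether the closure of the image of $\mathrm H$ has an interior point.

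We now describe the proof. Given a generic representation $\rho$, we apply $R$ Dehn twists along each of $g$ disjoint curves, and look for a large oper whose holonomy matches the twisted representation. To leading order, this oper is determined by $R\eta$, where $\eta$ is a holomorphic $1$-form with values in a Cartan subalgebra. We choose a real curve on which all the zeros of all the roots of $\eta$ lie on one oval. At each of these points, which we call nodes, the equation reduces to a level crossing of Landau--Zener type for a subgroup $\mathrm{SL}_2(\C)$. This makes the holonomy computable for every $\G$.

The parameters of the oper allow us to match half of the coordinates of $\rho$ exactly. Matching the others approximately is a Diophantine problem. We solve it by moving the curve a distance of order $(\log R)^2/R$. The crossing parameters $a$ then have size $\log R$, and the non-linear terms $a\log|a|$ in the crossing amplitudes produce a dense line in the relevant torus.

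Several ingredients are borrowed. The use of transported flags follows Fock and Goncharov \cite{FG06}. The comparison of an abelianized local system with the WKB approximation follows the philosophy of Gaiotto, Moore and Neitzke \cite{GMN13} and Hollands and Neitzke \cite{HN20}, although we use no conjecture from higher rank exact WKB analysis. WKB estimates were used to construct rank two connections with Fuchsian monodromy in \cite{BDHH21}.

\subsection{Conventions and content}
Throughout, $g\geq3$ and $m=g-1$. The argument does not apply in genus two, and we leave that case open; see the remark after Lemma \ref{genell}.

A \emph{local system} is a flat principal bundle, and a \emph{frame} is a local horizontal section. If a frame $p$ returns as $pW$ after continuation along a loop, then $W$ is the holonomy of the loop in that frame. A \emph{flag} is a local horizontal section of the associated bundle of Borel subgroups. A frame $p$ and a Borel subgroup $B'<\G$ determine a flag $p\cdot B'$. Two flags are \emph{transverse} if they are opposite. In a group, $1+o(1)$ denotes an element tending to the identity.

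\subsection{Roadmap}
Section \ref{opers} recalls the explicit form of opers. Section \ref{curves} constructs the real curve and proves the Diophantine statement. Section \ref{abel} introduces coordinates for a generic local system, and Section \ref{wkb} computes them asymptotically for large opers. Theorem \ref{main} is proved in Section \ref{final}.

\section{$\G$-opers}\label{opers}

\subsection{Lie theory preliminaries}
Fix opposite Borel subgroups $B=TN$ and $\bar B=T\bar N$ of $\G$. Let $\ft$ be the Lie algebra of $T$, let $\fa\subset\ft$ be the real span of the coroots, and let $\fa^+$ be the open positive chamber. For $t\in T$, we write $t^\alpha$ for the value of a root and define $\log|t|\in\fa$ by $\alpha(\log|t|)=\log|t^\alpha|$. An element of $\G$ is \emph{loxodromic} if it is conjugate to some $t$ with $\log|t|\in\fa^+$. The Killing form satisfies $(\alpha^\vee,\lambda)=w_\alpha\alpha(\lambda)$ for constants $w_\alpha>0$.

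A positive root $\alpha$ determines a subgroup $S_\alpha$, which we identify with $\mathrm{SL}_2(\C)$ so that the root group of $\alpha$ is upper triangular. We put $f_\alpha=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)\in\mathfrak s_\alpha$ and $\fl_\alpha=\ker\alpha\oplus\mathfrak s_\alpha$.

Let $\{f,h,e\}$ be a principal $\mathfrak{sl}_2$-triple with $h\in\fa^+$, and let $V=\ker\ad e$. By Kostant \cite{Kos63,Kos78}, the slice $f+V$ maps isomorphically to $\mathfrak g/\!/\G$ and meets each regular orbit once, transversally. Moreover, the adjoint action gives an isomorphism $N\times(f+V)\simeq f+\mathfrak b$.

For $\lambda\in\ft$, let $\sk(\lambda)\in f+V$ be the element with the same invariants as $\lambda$. The map $\sk$ is polynomial and invariant under the Weyl group. If $\lambda$ is regular, a unique element of $\bar N$ carries $\lambda$ to $f+\lambda$, and a unique element of $N$ carries $f+\lambda$ to $\sk(\lambda)$. Their product $\Gamma(\lambda)$ satisfies $\sk(\lambda)=\Ad\Gamma(\lambda)\,\lambda$. For $\chi\in\C^*$,
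\begin{equation}\label{homog}
\sk(\chi^2\lambda)=\chi^2\Ad(\chi^h)\sk(\lambda),\qquad \Gamma(\chi^2\lambda)=\chi^h\Gamma(\lambda)\chi^{-h}.
\end{equation}

\subsection{Explicit models}
Equip a marked Riemann surface $X$ with its Fuchsian projective atlas and a lift of the transition maps to $\mathrm{SL}_2(\C)$. For each change of chart $w(z)$, the lift provides an affine function $\chi(z)$ with $dw/dz=\chi^{-2}$. Let $q$ be a collection of holomorphic $V$-valued functions in the charts with $q_w=\chi^2\Ad(\chi^h)q_z$. This is the same as a point of the Hitchin base. For $R>0$, the equations and gluing rules
\begin{equation}\label{model}
\frac{dY}{dz}=R(f+q)Y,\qquad Y_w=\chi^h\exp\Big(-\frac{\chi'}{R\chi}\,e\Big)Y_z
\end{equation}
for $\G$-valued functions define a $\G$-local system on $X$, and the associated $\Gad$-local system is an oper. For $R=1$ this is the usual parameterization of all opers on $X$ \cite{BD05}. The general case is obtained by applying the constant gauge transformation $R^{-h/2}$ and rescaling $q$. We also call the $\G$-local systems \eqref{model} opers.

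In particular, the holonomy of every $\Gad$-oper lifts to $\G$. The obstruction to lifting is locally constant on $\Hom(\pi,\Gad)$, so the condition in Theorem \ref{main} is necessary.

\section{Real curves and their nodes}\label{curves}

\subsection{The curve}
On the unit circle $C$, mark the points $o_j=e^{\pi ij/m}$ for $j\in\Z/2m$, and let $I_j$ be the arc from $o_j$ to $o_{j+1}$. Put $p_0=0$ and $p_l=(1-\delta)o_{2l-1}$ for $1\le l\le m$, with $\delta$ small. Remove from the closed unit disc a small round disc around each $p_l$, with boundary $\gamma_l$, and call the result $\Sigma^+$. Let $X=\Sigma^+\cup\Sigma^-$ be its double. This is a real curve of genus $g$ with ovals $C,\gamma_0,\dots,\gamma_m$. We orient the ovals counterclockwise, so that $C$ is homologous to $\sum\gamma_l$ in both halves.

The radial segment starting at $o_j$ ends on $\gamma_{l(j)}$, where $l(j)=0$ for $j$ even and $l(2k-1)=k$. Its double is a closed curve $\beta_j$. We orient $\beta_j$ so that it crosses $C$ from $\Sigma^+$ to $\Sigma^-$ for $j$ even, and in the other direction for $j$ odd. The topological type of this configuration does not depend on $\delta$ or on the radii, and we regard it as fixed on $\Sigma$.

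For $r=(r_0,\dots,r_m)\in\R^g$, let $u_r$ be the harmonic function on $\Sigma^+$ equal to $0$ on $C$, to $-r_0/2$ on $\gamma_0$, and to $r_l/2$ on $\gamma_l$ for $l\geq1$. By reflection, $\theta_r=2\partial u_r$ extends to a holomorphic $1$-form on $X$. These forms constitute a real form of $H^0(X,\mathcal K)$. The form $\re\theta_r$ restricts to zero on every oval, and $\re\int_{\beta_j}\theta_r=r_{l(j)}$.

\begin{lemma}\label{curve}
Let $\Omega$ be open and relatively compact in $(0,\infty)^g$. The curve $X$ can be chosen so that, for all $r\in\Omega$, the form $\re\theta_r$ is strictly positive along every $\beta_j$. Then $\theta_r$ has one simple zero $z_j(r)$ in the interior of each $I_j$, and no other zeros.
\end{lemma}

\begin{proof}
Let $\mathcal G_l=\log|(1-\bar p_lz)/(z-p_l)|$, let $d(z)=\min_l|z-p_l|$, and put $v_r=-r_0\mathcal G_0+\sum_{l\geq1}r_l\mathcal G_l$. Along the segment from $0$ to $o_j$ with $j$ even, the first term has derivative $r_0/|z|$ and the others contribute $O(\delta)$. Along the segment from $o_{2l-1}$ to $p_l$, the term $r_l\mathcal G_l$ has derivative at least $r_l/|z-p_l|\geq r_l/\delta$ and the others contribute $O(1)$. Fix $\delta$ so small that on all these segments the derivative of $v_r$ is at least a positive constant times $1/d(z)$.

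Take $\gamma_l=\{\mathcal G_l=M\}$ with $M$ large. On $\gamma_l$ we have $\mathcal G_k=\mathcal G_k(p_l)+O(e^{-M})$ for $k\neq l$. Solving a linear system, we find $\tilde r=r+O(1/M)$ such that $v_{\tilde r}-2Mu_r$ vanishes on $C$ and equals a bounded combination of the functions $\mathcal G_k-\mathcal G_k(p_l)$ on $\gamma_l$. By the maximum principle and the gradient estimate up to the boundary, applied at scale $d(z)$, its gradient is $O(e^{-M}/d(z))$. The gradient of $v_{\tilde r}-v_r$ is $O(1/Md(z))$. This proves positivity for large $M$.

It follows that the normal derivative of $u_r$ along $C$ has alternating signs at the points $o_j$. So $\theta_r$ vanishes in each of the $2g-2$ arcs $I_j$, and this accounts for all of its zeros.
\end{proof}

Let $\varphi_j(r)$ be the meromorphic $1$-form with zero periods along the $\gamma_l$ and with simple poles of residue $\delta_{jk}-1/2m$ at the points $z_k(r)$. Then $Q_j(r)=\theta_r\varphi_j(r)$ is a non-zero holomorphic quadratic differential. For $\ell=(\ell_0,\dots,\ell_m)\in\fa^g$, write $\alpha(\ell)=(\alpha(\ell_l))_l\in\R^g$.

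\begin{lemma}\label{genell}
Consider the open set of $\ell\in\fa^g$ such that $\alpha(\ell)\in\Omega$ for all $\alpha>0$. For $\ell$ in a dense open subset of it, the points $z_j(\alpha(\ell))$ are distinct and the differentials $Q_j(\alpha(\ell))$ are pairwise non-proportional, as $j$ ranges over $\Z/2m$ and $\alpha$ over the positive roots.
\end{lemma}

\begin{proof}
For a single root, the residue vectors of the $\varphi_j$ are pairwise non-proportional because $2m\geq4$. For distinct positive roots $\alpha,\alpha'$, the map $\ell\mapsto(\alpha(\ell),\alpha'(\ell))$ is open. It therefore suffices to show that neither $z_j(r)$ nor the line $\C Q_j(r)$ is constant on an open subset of $\Omega$. For $z_j$, this holds because the canonical system has no base points.

Suppose that $Q_j(r)\in\C^*Q$ for $r$ in an open set. The residues of $Q/\theta_r$ at the zeros other than $z_j(r)$ are then equal. The pairs $(\theta,z)$, where $\theta\in H^0(X,\mathcal K)$ has simple zeros and $\theta(z)=0$, form an irreducible variety, since it is open in a vector bundle over $X$. The pairs $(\theta_r,z_j(r))$ are Zariski dense in it. Hence, for every pair $(\theta,z)$, the residues of $Q/\theta$ at the zeros other than $z$ are equal. Applying this to $(\theta_r,z_{j+1}(r))$ shows that $\varphi_j(r)$ has the same residue at $z_j(r)$ and at $z_{j+2}(r)$, which is false.
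\end{proof}

\textbf{Remark:} In genus two one has $Q_0=-Q_1$, because of the hyperelliptic involution, so the lemma fails.

\subsection{Deforming the curve}\label{deform}
Fix $\ell$ as in Lemma \ref{genell}, and let $\eta$ be the $\ft$-valued holomorphic $1$-form with $\alpha(\eta)=\theta_{\alpha(\ell)}$ for all $\alpha$. The zeros of the forms $\alpha(\eta)$ are the \emph{nodes}. They form a finite set $\cN\subset C$, and exactly one positive root $\alpha_\nu$ vanishes on $\eta$ at a node $\nu$. Let $C^+$ be the curve $C$, starting at $o_0$, with small detours into $\Sigma^+$ around the nodes.

Give $\R^\cN$ the inner product $\langle a,a'\rangle=\sum w_{\alpha_\nu}a_\nu a'_\nu$, and put
\[
\cZ=\Big\{a\in\R^\cN:\sum a_\nu\alpha_\nu^\vee=0\Big\},\qquad\text{so that}\qquad \cZ^\perp=\{(\alpha_\nu(c))_\nu:c\in\fa\}.
\]
Let $\pr$ be the orthogonal projection onto $\cZ$. The group $\cZ_\Z=\cZ\cap\Z^\cN$ is a lattice in $\cZ$. For $a\in\cZ_\C=\cZ\otimes\C$, let $\omega_a$ be the $\ft$-valued meromorphic $1$-form with simple poles of residue $a_\nu\alpha_\nu^\vee$ at the nodes and with zero periods along the $\gamma_l$.

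Fix a disc in $X$ disjoint from all the curves $C,\gamma_l,\beta_j$, and let $\mu$ be a smooth Beltrami differential supported in it. For small real $s$, let $X_s$ be the Riemann surface defined by $s\mu$. Let $\eta_s$ be the holomorphic form on $X_s$ with the same $\gamma_l$-periods as $\eta$. The nodes move to zeros $\nu(s)$ of $\alpha_\nu(\eta_s)$. Integrating near $C$, define
\[
\Delta_\nu(s)=\re\int_{o_0}^{\nu(s)}\alpha_\nu(\eta_s).
\]
Then $\Delta(s)\in\R^\cN$ is smooth in $s$, and $\Delta(0)=0$.

\begin{proposition}\label{kron}
Let $\Lambda:\cZ\to\R^\cN$ be any linear map, and put
\begin{equation}\label{Psi}
\Psi(x)_\nu=-x_\nu\log|x_\nu|+(\Lambda x)_\nu .
\end{equation}
One can choose $\mu$ so that all coordinates of $x=\pr\Delta'(0)$ are non-zero and the ray $\R_{>0}\cdot\pr\Psi(x)$ is dense in $\cZ/\cZ_\Z$.
\end{proposition}

\begin{proof}
We first derive a variational formula of Rauch type. The derivative $\dot\eta$ at $s=0$ is a closed form with $(0,1)$-part $\mu\eta$ and zero $\gamma_l$-periods. On the surface cut along the $\gamma_l$ it has a primitive $\psi$ with $\psi(o_0)=0$. Since $\alpha_\nu(\eta)$ vanishes at $\nu$, we have $\Delta'_\nu(0)=\re\alpha_\nu(\psi(\nu))$. Apply Stokes' theorem to $(\psi,\omega_a)$. The terms along the cuts cancel, because $\psi$ has constant jumps and $\omega_a$ has zero periods. Hence, for a universal constant $c_0\ne0$,
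\begin{equation}\label{rauch}
\langle a,\Delta'(0)\rangle=\re\Big(c_0\int_X\mu\,(\eta,\omega_a)\Big),\qquad a\in\cZ .
\end{equation}

Suppose that $a\in\cZ$ has coordinates $a_\nu=a_{\alpha_\nu}$ depending only on the root. Then $\sum a_\alpha\alpha^\vee=0$ and $\omega_a=\sum a_\alpha\alpha^\vee\,d\log\alpha(\eta)$. Indeed, this expression is independent of the chart, and its $\gamma_l$-periods vanish because the ratios $\alpha(\eta)/\alpha'(\eta)$ are real and non-zero on $\gamma_l$. In a chart we find $(\eta,\omega_a)=\sum a_\alpha(\alpha^\vee,\eta')=0$.

Now let $\nu=z_j(\alpha(\ell))$. Let $\mathbf e_\nu\in\R^\cN$ be the basis vector, and let $\mathbf e_\alpha$ be the mean of the basis vectors over the zeros of $\alpha(\eta)$. Then $\pr\mathbf e_\nu=(\mathbf e_\nu-\mathbf e_\alpha)+\pr\mathbf e_\alpha$, and the last term is of the kind just considered. So \eqref{rauch} gives
\[
x_\nu=\re\Big(c_0\int_X\mu\,Q_j(\alpha(\ell))\Big).
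\]
As $\mu$ varies, $x$ fills a subspace of $\cZ$. By Lemma \ref{genell}, the coordinates $x_\nu$ are non-zero and pairwise non-proportional linear forms on this subspace.

For $0\neq a\in\cZ$, the second derivative of $\langle a,\Psi(x)\rangle$ in a direction $x'$ of the subspace is $-\sum w_{\alpha_\nu}a_\nu(x'_\nu)^2/x_\nu$. For general $x'$ this is a non-zero rational function of $x$, since the poles lie on distinct hyperplanes. Thus $\langle a,\Psi(x)\rangle$ vanishes on a nowhere dense set. Choose $x$ outside the coordinate hyperplanes, and outside these sets for all non-zero $a$ in the lattice dual to $\cZ_\Z$. Kronecker's theorem completes the proof.
\end{proof}

\section{Abelianization along an oval}\label{abel}

\subsection{Generic local systems}
Let $E$ be a $\G$-local system on $\Sigma$ whose holonomy along each $\gamma_l$ is regular semi-simple. A \emph{framing} is a horizontal reduction to $T$ along each $\gamma_l$. We denote the holonomy of this reduction by $t_l\in T$. We call $E$ \emph{loxodromic} if all the $t_l$ are. In that case we always use the framing with $\log|t_l|\in\fa^+$.

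Let $p$ be a frame of the reduction at the point where $\beta_j$ meets $\gamma_{l(j)}$. Transport the flag $p\cdot B$ forward along $\beta_j$ to $o_j$, and transport $p\cdot\bar B$ backward to $o_j$. One of these flags travels through $\Sigma^+$ and the other through $\Sigma^-$. We call them $F_j^+$ and $F_j^-$ accordingly.

The two flags are transverse exactly when the holonomy of $\beta_j$ in the frame $p$ lies in $\bar NTN$. In that case we denote its $T$-component by $\tau_l$, using $j=0$ for $l=0$ and $j=2l-1$ for $l\geq1$. A Dehn twist along $\gamma_l$, in the appropriate direction, replaces $\tau_l$ by $\tau_lt_l^{-1}$. It changes neither the other $\tau_k$ nor the framed local system on the surface cut along $\gamma_0,\dots,\gamma_m$.

Two transverse flags intersect in a maximal torus. The finitely many flags containing this torus form their \emph{apartment}.

\begin{definition}
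The local system $E$ is generic if the following hold over $I_j$, for every $j$ and every framing.
\begin{enumerate}
\item $F_j^+$ is transverse to $F_{j+1}^+$, and $F_j^-$ is transverse to $F_{j+1}^-$.
\item Every flag in the apartment of the first pair is transverse to every flag in the apartment of the second.
\end{enumerate}
\end{definition}

\begin{lemma}\label{generic}
There is a dense open subset of $\Hom(\pi,\G)$ which consists of generic loxodromic representations, and on which the map $\rho\mapsto(\log|t_l|)_l\in\fa^g$ is open.
\end{lemma}

\begin{proof}
Since $\G$ is simply connected, the variety $\Hom(\pi,\G)$ is irreducible \cite{Li93}. Framings form a finite cover of the locus where they exist, so genericity is a Zariski open condition.

To see that it is non-empty, take a local system on $\Sigma^+$ which is trivial along $C$. This is a representation of a free group of rank $m\geq2$. The two loops whose invariant flags are $F_j^+$ and $F_{j+1}^+$ are part of a free basis, so a general choice makes these flags transverse for all $j$ and all framings. Put the mirror image on $\Sigma^-$. Glue the halves by the identity along the $\gamma_l$ and by a general element of $\G$ along $C$. The result is generic.

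Finally, the map to $(\G/\!/\G)^g$ given by the classes of the $\rho(\gamma_l)$ is surjective. It is therefore a submersion on a dense Zariski open set, and the remaining claims follow.
\end{proof}

\subsection{Coordinates}\label{coords}
Let $E$ be generic and loxodromic, and let $\eta$ be as in Section \ref{deform}. Near $C$, write $\re\eta=du$, where $u$ is $\fa$-valued and vanishes on $C$. A \emph{segment} is a component $J$ of $C\setminus\cN$. Let $B_J=TN_J$ be the Borel subgroup whose roots are negative on $u$ along the $\Sigma^+$ side of $J$, and let $\bar B_J=T\bar N_J$ be its opposite. If $J$ contains $o_j$, then $B_J=B$ for $j$ even and $B_J=\bar B$ for $j$ odd. Crossing a node $\nu$ exchanges the roots $\pm\alpha_\nu$ and preserves the others.

Let $\mathcal T_j^+$ be the $T$-torsor of frames $p$ over $I_j$ such that $p\cdot B_J$ equals $F_j^+$ when $J\ni o_j$, and equals $F_{j+1}^+$ when $J\ni o_{j+1}$. For every segment $J$ meeting $I_j$, put $F_J^+=p\cdot B_J$. Define $\mathcal T_j^-$ and $F_J^-$ in the same way, using $\bar B_J$.

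A frame $p$ over $J$ is \emph{adapted} if $p\cdot B_J=F_J^+$ and $p\cdot\bar B_J=F_J^-$. By genericity, the adapted frames form a $T$-torsor. Each of them is congruent modulo $N_J$ to a unique element of $\mathcal T_j^+$, and modulo $\bar N_J$ to a unique element of $\mathcal T_j^-$. This gives two $T$-equivariant ways of continuing an adapted frame across a node. We call them the \emph{upper} and \emph{lower} continuations.

Choose an adapted frame at $o_0$ and carry it around $C$ by upper continuation. We obtain frames $p_J$, and on returning to $o_0$ the initial frame has been multiplied by some $t_C\in T$. At a node $\nu$ leading from $J$ to $J'$, define $g_\nu\in\G$ and $d_\nu\in T$ by
\[
p_{J'}=p_J\,g_\nu=(\text{lower continuation of }p_J)\,d_\nu .
\]

\begin{lemma}\label{shape}
We have $g_\nu\in S_{\alpha_\nu}$ and $d_\nu=\alpha_\nu^\vee(\delta_\nu)$ with $\delta_\nu\in\C^*$. According to whether $\alpha_\nu$ is a root of $B_J$ or of $B_{J'}$,
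\begin{equation}\label{node}
g_\nu=\begin{pmatrix}\delta_\nu&\sigma_\nu\\ \sigma'_\nu&1\end{pmatrix}
\qquad\text{or}\qquad
g_\nu=\begin{pmatrix}1&\sigma_\nu\\ \sigma'_\nu&\delta_\nu^{-1}\end{pmatrix}.
\end{equation}
Here $\sigma_\nu\sigma_\nu'\neq0$, so that $\delta_\nu\neq1$. Moreover, $t_C=\prod t_l$ and $\prod d_\nu=1$.
\end{lemma}

\begin{proof}
By construction, $g_\nu$ lies in both $N_JN_{J'}$ and $\bar N_Jd_\nu\bar N_{J'}$. These sets lie in opposite parabolic subgroups whose intersection is $TS_{\alpha_\nu}$. Projecting both factorizations to this Levi subgroup gives the first claims and \eqref{node}. The off-diagonal entries are non-zero because $F_J^+$ is transverse to $F_{J'}^-$ and $F_{J'}^+$ is transverse to $F_J^-$.

Cut $\Sigma^+$ into $g$ annuli by $m$ disjoint arcs which miss the $\beta_j$, the $l$-th arc joining $I_{2l-2}$ to $I_{2l-1}$ around $\gamma_l$. The reduction along $\gamma_l$ extends over the annulus containing it, and so does the flag which defines $F_j^+$. Along each cutting arc, the flags from the two sides are transverse. This identifies the reductions on both sides with $\mathcal T_j^+$, as above. We obtain a $T$-local system on $\Sigma^+$ with holonomy $t_l$ along $\gamma_l$ and $t_C$ along $C$. Thus $t_C=\prod t_l$. The same argument in $\Sigma^-$ shows that lower continuation around $C$ also has holonomy $\prod t_l$. Hence $\prod d_\nu=1$.
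\end{proof}

\begin{proposition}\label{converge}
Let $E_n$ be loxodromic local systems, each equipped with frames over the segments. Suppose that:
\begin{enumerate}
\item the transitions between consecutive frames around $C$ converge to those of $E$;
\item in the frame over the segment $J\ni o_j$, the flags $F_j^+$ and $F_j^-$ of $E_n$ converge to $B_J$ and $\bar B_J$;
\item $t_l(E_n)\to t_l(E)$ and $\tau_l(E_n)\to\tau_l(E)$ for all $l$.
\end{enumerate}
Then the holonomy representations of $E_n$, in the frames at $o_0$, converge to that of $E$.
\end{proposition}

\begin{proof}
Cut $\Sigma$ along the $\gamma_l$. The fundamental group of the cut surface is generated by $C$ and by $2m$ loops. These start at $o_{2l-1}$, follow $\beta_{2l-1}$ in $\Sigma^\pm$, go around $\gamma_l$, and return.

The holonomy of such a loop fixes $F_{2l-1}^\pm$, and its image in the torus quotient of this Borel subgroup is given by $t_l$. Suitably oriented, it carries $F_{2l-2}^\pm$ to $F_{2l}^\pm$, both transported along $C$ to $o_{2l-1}$, since these come from the same flag along $\gamma_0$. The unipotent radical of a Borel subgroup acts simply transitively on the transverse flags. So this holonomy is a continuous function of $t_l$ and the three flags. It follows that $E_n$ converges to $E$ on the cut surface.

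The reductions along the boundary circles then converge as well, because the $t_l(E)$ are regular. In convergent frames of these reductions, the gluing along $\gamma_l$ is an element of $T$. Its product with the $T$-component of the transport along the cut curve $\beta_j$ is $\tau_l$. By (3), the gluings converge.
\end{proof}

\section{Asymptotics of the holonomy}\label{wkb}

Fix $X$, $\eta$ and $\mu$ as in Section \ref{deform}. Let $R\to\infty$ and put $L=\log R$. We consider the following data:
\begin{itemize}
\item a real number $s=O(L^2/R)$;
\item a $\ft$-valued meromorphic $1$-form $\omega$ on $X_s$ with bounded $\gamma_l$-periods and with simple poles of residue $a_\nu\alpha_\nu^\vee$ at the points $\nu(s)$, where $|\re a_\nu|\asymp L$ and $\im a_\nu=O(1)$;
\item an element $c\in\ft$ with $c=O(L^2)$.
\end{itemize}
Here $\asymp$ means that the ratio is bounded above and below by positive constants. All estimates are uniform once the implied constants are fixed. The projective charts of $X_s$ are chosen to depend continuously on $s$. In this section we write $\eta$ for $\eta_s$, and we identify $1$-forms with their coefficients in a chart.

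The derivative $d\sk_\lambda(\alpha^\vee)$ is odd under the reflection in $\alpha$, so it is divisible by $\alpha(\lambda)$. Therefore $d\sk_\eta(\omega)$ is holomorphic. By \eqref{homog} and \eqref{model}, the equation
\begin{equation}\label{oper}
Y'=\big(R\,\sk(\eta)+d\sk_\eta(\omega)\big)Y
\end{equation}
defines an oper on $X_s$.

\subsection{Block diagonalization}
We need a version of Sibuya's splitting theorem (see \cite{Was65}). We include the proof in order to have uniform bounds.

\begin{lemma}\label{split}
Let $\fl$ be $\ft$ or $\fl_\alpha$, with orthogonal complement $\fm$. Let $A_0\in\fl$ be such that $\ad A_0$ is invertible on $\fm$. Let $A=A_\fl+A_\fm$ be holomorphic on a disc and uniformly close enough to $A_0$. On the concentric disc of half the radius, there is a holomorphic $\fm$-valued function $\xi=O(\|A_\fm\|_\infty)$ such that $Z=e^\xi Z_1$ transforms $Z'=RAZ$ into $Z_1'=RA_1Z_1$, where
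\[
A_1\in\fl,\qquad A_1=A_\fl+O(\|A_\fm\|_\infty^2).
\]
The constants depend only on $A_0$, and $\xi$ depends holomorphically on $A$.
\end{lemma}

\begin{proof}
We have $A_1=\Ad(e^{-\xi})A-R^{-1}e^{-\xi}(e^\xi)'$. Solving the condition $A_1\in\fl$ for $\xi'$ gives
\[
R^{-1}\xi'-[A_0,\xi]=\Phi(\xi,A),
\]
where $\Phi$ is holomorphic, $\Phi(0,A)=A_\fm$, and $\partial_\xi\Phi(0,A_0)=0$.

Inscribe a square in the disc so that, for each eigenvalue $\lambda$ of $\ad A_0$ on $\fm$, the function $\re(\lambda z)$ has its maximum at a single vertex $z_\lambda$. On the generalized $\lambda$-eigenspace, the operator
\[
\phi\longmapsto R\int_{z_\lambda}^z e^{R(z-w)\ad A_0}\phi(w)\,dw
\]
is a right inverse of $R^{-1}\partial_z-\ad A_0$ on bounded holomorphic functions on the square. Its norm is bounded independently of $R$ and of the size of the square. The contraction principle now gives $\xi$, with $\xi$ and $R^{-1}\xi'$ both $O(\|A_\fm\|_\infty)$. The estimate for $A_1$ follows because $[\fl,\fm]\subset\fm$.
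\end{proof}

\subsection{Away from the nodes}
Away from the nodes, put $Y=\Gamma(\eta)Z$. We call this the \emph{diagonal gauge}. Equation \eqref{oper} becomes $Z'=(R\eta+A)Z$ with $A=O(L)$. The $\ft$-component of $A$ is $\omega-\kappa$, where $\kappa$ is the $\ft$-component of $\Gamma(\eta)^{-1}\Gamma(\eta)'$.

By \eqref{homog} and \eqref{model}, changes of chart act by $Z_w=\chi^h(1+O(1/R))Z_z$. Comparing $\ft$-components for $\omega=0$ and letting $R\to\infty$, we see that $d+\kappa$ is a connection on the $T$-bundle with transition functions $\chi^h$. So the equations
\[
t'=(R\eta+\omega-\kappa)\,t
\]
define a $T$-local system $\cL$ on the complement of the nodes.

Let $U$ be a simply connected open set which avoids the nodes and is independent of $R$. A frame $Y$ of the oper is \emph{asymptotic} on $U$ to a frame $t$ of $\cL$ if $Y=\Gamma(\eta)(1+o(1))\,t$, locally uniformly on $U$.

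\begin{lemma}\label{frames}
\begin{enumerate}
\item Every point other than a node has a neighborhood on which each frame of $\cL$ admits an asymptotic frame.
\item Suppose that a frame satisfies $Y=\Gamma(\eta)(1+o(1))\,\tilde t$ on $U$, for some $T$-valued function $\tilde t$. Then $Y$ is asymptotic to the frame of $\cL$ which agrees with $\tilde t$ at a given point.
\item Suppose that $\log|t|=o(R)$ at a point of $U$ lying on an oval. Then two frames asymptotic to $t$ differ by a constant $1+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Lemma \ref{split} with $\fl=\ft$; the error is $O(L^2/R)$.

For (2), compare $Y$ locally with a frame asymptotic to some $t$. Then $t^{-1}(1+o(1))\tilde t$ is constant. Its $T$-component in $\bar NTN$, which is $t^{-1}\tilde t\,(1+o(1))$, is also constant.

In (3), the constant $W$ satisfies $tWt^{-1}=1+o(1)$. So $W\in\bar NTN$, its $T$-component is $1+o(1)$, and its root coordinates satisfy $t^\alpha W_\alpha=o(1)$ for all roots $\alpha$. The form $\re\alpha(\eta_0)$ vanishes on the tangent to the oval but not on the normal. Hence $|t^\alpha|\geq1$ at some fixed point of $U$, and $W_\alpha=o(1)$.
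\end{proof}

Let $t$ be the frame of $\cL$ along $C^+$ with $t(o_0)=\exp c$. At points of $C$ away from the nodes, $\log|t|=O(L^2)$. By Lemma \ref{frames}, frames which are asymptotic to $t$ near different points of one segment agree up to $1+o(1)$ after continuation along it.

\begin{proposition}\label{handles}
Suppose that the holonomies $\hol_\cL(\gamma_l)$ stay in a compact subset of $\{\log|\cdot|\in\fa^+\}$. For large $R$, the oper \eqref{oper} is loxodromic, the $\tau_l$ are defined, and
\[
t_l=\hol_\cL(\gamma_l)(1+o(1)),\qquad \log|\tau_l|=R\ell_l+o(R).
\]
In a frame asymptotic to $t$ near $o_j\in J$, the flags $F_j^+$ and $F_j^-$ converge to $B_J$ and $\bar B_J$.
\end{proposition}

\begin{proof}
Apply parts (1) and (3) of Lemma \ref{frames} around $\gamma_l$. In the diagonal gauge, the holonomy of $\gamma_l$ is $\hol_\cL(\gamma_l)(1+o(1))$. This gives the formula for $t_l$, and shows that the framing contains a frame with value $1+o(1)$ at any given point of $\gamma_l$.

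By Lemma \ref{curve}, $\re\eta$ takes values in $\fa^+$ along $\beta_j$. Transport along a short arc of $\beta_j$ has the form $(1+o(1))\,t_*(1+o(1))$, where $\log|t_*|=R\re\int\eta+o(R)$. Conjugation by $t_*$ contracts $\bar N$, and conjugation by $t_*^{-1}$ contracts $N$. So the transport can be rewritten as
\[
\bar n\,t_*t_{**}\,n,\qquad\text{with }\bar n\in\bar N,\ t_{**}\in T,\ n\in N\text{ all equal to }1+o(1).
\]
For the same reason, this form is preserved when arcs are concatenated. Taking the whole of $\beta_j$ gives the claims about $\tau_l$.

Now take the arc from $\gamma_{l(j)}$ to a point slightly before $o_j$. At this point the forward flag is $o(1)$-close to $B$ in the diagonal gauge, and $|t^\alpha|\le1$ for all $\alpha>0$. In the asymptotic frame, the flag is therefore $t^{-1}\bar nt\cdot B$ with $\bar n=1+o(1)$ in $\bar N$, and this tends to $B$. Using a point slightly after $o_j$, we see likewise that the backward flag tends to $\bar B$.
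\end{proof}

\subsection{At a node}
Beyond a node $\nu$, the frame $t$ differs from its continuation around $\nu$ through $\Sigma^-$ by the holonomy of $\cL$ along a small clockwise loop. We call this holonomy $d_\nu$.

\begin{proposition}\label{crossing}
We have $d_\nu=\alpha_\nu^\vee(\delta_\nu)$ with $\delta_\nu=\zeta_\nu(s)e^{-2\pi ia_\nu}$, where $\zeta_\nu$ is a continuous function of $s$ alone and $\prod\alpha_\nu^\vee(\zeta_\nu)=1$.

Suppose that $\delta_\nu$ stays away from $1$. Then there are frames $Y$ and $\hat Y$, asymptotic to $t$ near points of $C$ just before and just after $\nu$, such that $Y^{-1}\hat Y\in S_{\alpha_\nu}$. The diagonal entries of this matrix are those of \eqref{node}, up to $o(1)$. Its upper right entry $\sigma_\nu$ is a non-vanishing holomorphic function of $(\omega,c)$, and
\begin{equation}\label{size}
\log|\sigma_\nu|=L(\re a_\nu+b_\nu)+\Psi(\re a)_\nu-R\Delta_\nu(s)-\alpha_\nu(\re c)+o(L).
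\end{equation}
Here the $b_\nu$ are real constants, and $\Psi$ is given by \eqref{Psi} for a linear map $\Lambda$ which does not depend on $\mu$.
\end{proposition}

\begin{proof}
Write $\alpha=\alpha_\nu$. Use a coordinate $z$ centered at $\nu(s)$, depending continuously on $s$, in which $\alpha(\eta)=z\,dz$. For $s=0$ we have $\alpha(u)=\re z^2/2$, and $C$ is one of the two diagonals.

\emph{Step 1: reduction to a scalar equation.} Suppose that no positive root other than $\alpha$ vanishes at $\lambda\in\ft$. Then $\lambda+f_\alpha$ is regular, so it is conjugate to $\sk(\lambda)$. By transversality of the slice, the conjugating element can locally be chosen holomorphic in $\lambda$. After rescaling $f_\alpha$ by a $T$-valued function, we obtain a holomorphic gauge transformation $P$ on a fixed disc which conjugates the $1$-form $\eta+f_\alpha dz$ to the leading coefficient $\sk(\eta)$ of \eqref{oper}. It is independent of $R$ and $\omega$.

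The matrix $P\exp(f_\alpha/z)$ conjugates $\eta$ to $\sk(\eta)$. It therefore differs from $\Gamma(\eta)$ by a single-valued $T$-valued function. The $\ker\alpha$-component of its logarithmic derivative is holomorphic at $0$. Hence the local holonomy of $d+\kappa$ lies in $\alpha^\vee(\C^*)$, which gives the formula for $d_\nu$. The product of the local holonomies of $d+\kappa$ over all nodes is $1$, which gives the relation among the $\zeta_\nu$.

In the gauge $P$, the coefficient of \eqref{oper} is $R(\eta+f_\alpha)+A$. Here $A=O(L)$ is holomorphic, and
\[
A=\omega+[\Xi,\eta+f_\alpha]-P^{-1}P'
\]
for a meromorphic function $\Xi$. Apply Lemma \ref{split} with $\fl=\fl_\alpha$. After a gauge transformation $1+O(L/R)$, the coefficient is replaced by its $\fl_\alpha$-component, up to $O(L^2/R)$. The $\ker\alpha$-component integrates to a single-valued function commuting with $S_\alpha$. The $\mathfrak s_\alpha$-component is
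\[
M=R\begin{pmatrix}z/2&0\\1&-z/2\end{pmatrix}+O(L).
\]
A diagonal gauge transformation $1+O(L/R)$ makes $M_{21}=R$. The columns of a solution are then $\big((y'+M_{11}y)/R,\ y\big)$, where $y''=Qy$ and $Q=\frac12\tr M^2-M_{11}'$. The commutator in $A$ is orthogonal to the leading term of $M$, so
\begin{equation}\label{scalar}
Q=\frac{R^2z^2}{4}+R\,b(z),\qquad b(z)=\frac{z\,\alpha(\omega)}{2}+b_*(z)+O(L^2/R).
\end{equation}
The function $b_*$ is holomorphic, independent of $R$ and $\omega$, and continuous in $s$. Put $\hat a=b(0)=a_\nu+b_*(0)+o(1)$, and let $b_\nu$ be the value of $\re b_*(0)$ at $s=0$.

\emph{Step 2: the frames.} We use the Liouville--Green theorem \cite[Ch.~6, Thm.~11.1]{Olv74} in the following form. Consider a path along which $Q\neq0$ and $\re\int\sqrt Q$ is non-decreasing. Suppose that $\mathcal V=\int|Q^{-1/4}(Q^{-1/4})''|\,|dz|$ is small. Then the solution with the same initial data as $Q^{-1/4}\exp\int\sqrt Q$ satisfies
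\[
Q^{1/4}y=e^{\int\sqrt Q}(1+O(\mathcal V)),\qquad (Q^{1/4}y)'=\sqrt Q\,e^{\int\sqrt Q}(1+O(\mathcal V)).
\]

On the universal cover of the punctured disc, put
\[
S(z)=\frac{Rz^2}{4}+\hat a\log z+\int_0^z\frac{b(w)-\hat a}{w}\,dw .
\]
At a fixed distance from $0$ we have $\sqrt Q=S'+O(L^2/R)$ and $\mathcal V=O(1/R)$. Fix small radii $\varrho\ll\varrho_0$. For $k\in\Z$, consider the sector
\[
\varrho/2<|z|<2\varrho,\qquad|\arg z-k\pi/2|<5\pi/8 .
\]
Each of its points can be reached from $\varrho_0e^{ik\pi/2}$ by a path which stays away from $0$ and along which $(-1)^k\re z^2$ decreases at a definite rate. Such paths can be taken polygonal in the variable $z^2$. We obtain solutions $y_k$, holomorphic in $\omega$, which satisfy
\[
y_k=z^{-1/2}e^{\mp S}(1+o(1)),\qquad y_k'=\mp\tfrac12Rz\,y_k\,(1+o(1))
\]
on this sector, with the upper sign for $k$ even. As functions on the disc, $y_{k+4}$ and $y_k$ are proportional. The factor is bounded above and below, because $\im\hat a=O(1)$.

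Form a matrix from the columns given by $y_k$ and $y_{k+1}$, with the odd index first. On the intersection of their sectors it equals
\[
\exp(f_\alpha/z)\,(1+o(1))\,\alpha^\vee(z^{1/2}e^{S}).
\]
Normalize its determinant by a scalar $1+o(1)$ and undo the reductions of Step 1. This gives a frame $Y_k=\Gamma(\eta)(1+o(1))\,\tilde t$, on a sector of opening $3\pi/4$ centered on a diagonal ray. The $T$-valued function $\tilde t$ does not depend on $k$, and $\log|\tilde t^\alpha|=2\re S+O(1)$.

Fix a point $z_1$ with $|z_1|=\varrho$ and put $t_\nu=\tilde t(z_1)^{-1}t(z_1)$. By Lemma \ref{frames}(2), the frames $Y_kt_\nu$ are asymptotic to the continuation of $t$. By \eqref{scalar},
\begin{align*}
\log|t_\nu^\alpha|={}&\alpha(\re c)+R\Delta_\nu(s)+O(1)\\
&+\re\Big(\int_{o_0}^{z_1}\alpha(\omega)-2a_\nu\log z_1-\int_0^{z_1}\Big(\alpha(\omega)-\frac{2a_\nu}{z}\,dz\Big)\Big).
\end{align*}
The last term is real linear in $\omega$ and continuous in $s$. Since $\im a$ and the periods of $\omega$ are bounded, we obtain
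\begin{equation}\label{tnu}
\log|t_\nu^\alpha|=\alpha(\re c)+R\Delta_\nu(s)+(\Lambda_1\re a)_\nu+o(L),
\end{equation}
where the linear map $\Lambda_1$ is computed at $s=0$.

We take $Y=Y_kt_\nu$ and $\hat Y=Y_{k\pm2}t_\nu$. The indices are chosen so that the two sectors contain the two rays of $C$, and the intermediate sector lies in $\Sigma^+$. The frames $Y_{i-1}$ and $Y_i$ share the column $y_i$, so they differ by a triangular matrix with diagonal $1+o(1)$. It is upper triangular if $\alpha(u)<0$ on the overlap of their sectors, and lower triangular otherwise. Passing from $J$ to $J'$ through $\Sigma^+$, and then through $\Sigma^-$, we find
\[
Y^{-1}\hat Y\in N_J\,t_+N_{J'}\ \cap\ \bar N_J\,d_\nu t_-\bar N_{J'}.
\]
Here $t_\pm=1+o(1)$ are diagonal, and all factors lie in $S_\alpha$. This determines the diagonal entries, as in Lemma \ref{shape}.

\emph{Step 3: the off-diagonal entries.} Put $W=Y_k^{-1}Y_{k\pm2}$, so that $\sigma_\nu=W_{12}\,t_\nu^{-\alpha}$. We claim that
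\begin{equation}\label{W}
\log|W_{12}|=\re\hat a\,\big(L-\log|\hat a|+1\big)+O(1).
\end{equation}
The Wronskian of $y_k$ and $y_{k+1}$ has size $R$. By Cramer's rule, $R|W_{12}|$ is comparable to the modulus of the Wronskian of $y_0$ and $y_2$. Likewise, $R|W_{21}|$ is comparable to that of $y_1$ and $y_3$.

Suppose first that $\re a_\nu>0$. On the real interval $[-\varrho_0,\varrho_0]$ we have
\[
Q=\big(R^2z^2/4+R\re\hat a\big)(1+o(1)),\qquad \mathcal V=O(1/L).
\]
So the Liouville--Green approximation for $y_2$ holds across the whole interval. Let $Q_0=R^2z^2/4+R\hat a$. Elementary integration gives
\[
\int_0^\varrho\sqrt{Q_0}\,dz=\frac{R\varrho^2}{4}+\hat a\log\varrho+\frac{\hat a}{2}\,(L-\log\hat a+1)+o(1).
\]
Furthermore,
\[
\sqrt Q-\sqrt{Q_0}=\frac{b-\hat a}{z}\cdot\frac{Rz}{\sqrt Q+\sqrt{Q_0}} .
\]
The first factor is $O(L)$. The second is bounded and equals $1+O(L/Rz^2)$. Hence
\[
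\int_0^\varrho\sqrt Q\,dz=S(\varrho)+\frac{\hat a}{2}\,(L-\log\hat a+1)+o(1).
\]
The same formula holds for the integral over $[-\varrho,0]$, with $S(-\varrho)$ in place of $S(\varrho)$, up to a term with bounded real part. Since $|y_2(-\varrho)|\asymp|e^{-S(-\varrho)}|$ and $|y_0(\varrho)|\asymp|e^{-S(\varrho)}|$, it follows that
\[
|y_0(\varrho)y_2(\varrho)|\asymp\exp\re\big(\hat a\,(L-\log\hat a+1)\big).
\]
At $\varrho$, the logarithmic derivatives of $y_0$ and $y_2$ are asymptotic to $-R\varrho/2$ and $R\varrho/2$. This proves \eqref{W} in the first case.

If $\re a_\nu<0$, the substitution $z\mapsto iz$ changes the sign of $\hat a$. The same computation shows that $\log|W_{21}|$ is the negative of the right side of \eqref{W}. Since $W_{12}W_{21}=\delta_\nu^{\pm1}-1+o(1)$ is bounded away from $0$ and $\infty$, we obtain \eqref{W} again.

Finally, replacing $\hat a$ by $\re a_\nu$ in the term $\re\hat a\,(1-\log|\hat a|)$ costs $O(\log L)$. So \eqref{tnu} and \eqref{W} give \eqref{size}, with $\Lambda=\mathrm{id}-\Lambda_1$.
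\end{proof}

\section{The image of the holonomy map}\label{final}

The estimates above control only absolute values, and only to leading order. Because the quantities are holomorphic in the parameters, this is enough to solve equations exactly.

\begin{lemma}\label{solve}
Let $\phi_n=(\phi_{n,1},\dots,\phi_{n,d})$ be holomorphic maps from a ball about $0\in\C^d$ to $(\C^*)^d$. Suppose that $M_{n,i}^{-1}\log|\phi_{n,i}(z)|\to\re z_i$ uniformly, where $M_{n,i}\to\infty$. Then, for each $p\in(\C^*)^d$ and all large $n$, the equation $\phi_n(z)=p$ has a solution, and these solutions can be chosen to tend to $0$.
\end{lemma}

\begin{proof}
Choose the branch of $\log(\phi_{n,i}/p_i)$ whose imaginary part at $0$ lies in $[0,2\pi)$. By the Borel--Carath\'eodory inequality, the maps with components $M_{n,i}^{-1}\log(\phi_{n,i}/p_i)$ converge locally uniformly to the identity. They therefore have zeros tending to $0$.
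\end{proof}

The following statement completes the proof of Theorem \ref{main}.

\begin{theorem}\label{dense}
Let $g\geq3$ and let $\mathcal U\subset\Hom(\pi,\G)$ be non-empty and open. There is a sequence of $\Sigma$-marked opers with holonomy in $\mathcal U$ whose underlying Riemann surfaces converge, in the moduli space of curves, to a real curve with $g+1$ ovals.
\end{theorem}

\begin{proof}
\emph{The target.} Shrink $\mathcal U$ so that it lies in the set given by Lemma \ref{generic}. Shrink it further so that, with $\ell=(\log|t_l|)_l$, the vectors $\alpha(\ell)$ for $\alpha>0$ remain in an open set $\Omega$ which is relatively compact in $(0,\infty)^g$. Choose $X$ by Lemma \ref{curve}. Since $\rho\mapsto\ell$ is open, some $\rho\in\mathcal U$ has $\ell$ as in Lemma \ref{genell}.

Let $t_l^0,\tau_l^0,\sigma_\nu^0,\delta_\nu^0$ be the coordinates of $\rho$ from Section \ref{abel}. Take $\Psi$ from Proposition \ref{crossing}, and then choose $\mu$ and $x=\pr\Delta'(0)$ by Proposition \ref{kron}. Write $\mathbf b=(b_\nu)\in\R^\cN$.

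Choose $a^0\in\C^\cN$ with $\zeta_\nu(0)e^{-2\pi ia^0_\nu}=\delta_\nu^0$. By Lemma \ref{shape} and Proposition \ref{crossing}, we have $\exp\big(2\pi i\sum a^0_\nu\alpha_\nu^\vee\big)=1$. Since $\G$ is simply connected, $\sum a_\nu^0\alpha_\nu^\vee$ is an integral combination of coroots. After changing the $a^0_\nu$ by integers, we may assume that $a^0\in\cZ_\C$.

\emph{The parameters.} Fix a small $\varepsilon>0$. By Proposition \ref{kron}, there are $\vartheta>0$ and $n^0\in\cZ_\Z$ such that
\[
v^0=\re a^0+n^0+\pr\mathbf b+\vartheta\pr\Psi(x)
\]
has norm less than $\varepsilon$. By Dirichlet's theorem, there are real numbers $K\to\infty$ and vectors $n_K\in\cZ_\Z$ with $n_K-Kx\to0$. Put
\[
R=\lfloor e^{K/\vartheta}\rfloor,\qquad s=\frac{K(L-\log K)}{R},
\]
so that $K=\vartheta L+o(1)$. Let $c_K\in\fa$ be the element for which $(\alpha_\nu(c_K))_\nu$ is the component in $\cZ^\perp$ of
\[
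L\mathbf b+K\Psi(x)-Rs\,\Delta'(0).
\]
Then $c_K=O(L^2)$.

Let $(v,c',w)$ range over a small fixed ball about the origin of $\cZ_\C\times\ft\times\ft^g$. Put
\[
a=a^0+n^0+n_K-v^0+v,\qquad c=c_K+Lc'.
\]
Let $\omega$ have residues $a_\nu\alpha_\nu^\vee$. Choose its $\gamma_l$-periods, affine in $w$, so that $\hol_\cL(\gamma_l)=t_l^0\exp w_l$. These periods can be taken bounded, because the $\gamma_l$-periods of $\eta_s$ are purely imaginary. All coordinates of $x$ are non-zero, so $|\re a_\nu|\asymp L$. Moreover,
\[
\delta_\nu=\delta_\nu^0\,e^{2\pi i(v_\nu^0-v_\nu)}(1+o(1))
\]
stays away from $1$. Thus all the results of Section \ref{wkb} apply.

\emph{The equations.} Uniformly on the ball, we have
\begin{align*}
\re a+\pr\mathbf b&=Kx-\vartheta\pr\Psi(x)+\re v+o(1),\\
\Psi(\re a)&=K\Psi(x)-(K\log K)\,x+O(\log L),\\
R\Delta(s)&=K(L-\log K)\,\Delta'(0)+o(1).
\end{align*}
Substitute these into \eqref{size}. The components in $\cZ^\perp$ cancel against $c_K$. In $\cZ$, the multiples of $x$ cancel by the choice of $s$, and the multiples of $\pr\Psi(x)$ cancel up to $o(1)$ because $K=\vartheta L+o(1)$. What remains is
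\[
L^{-1}\log|\sigma_\nu|\longrightarrow\re\big(v_\nu-\alpha_\nu(c')\big).
\]
Since $\ell_l=\log|t_l^0|$, Proposition \ref{handles} also gives
\[
R^{-1}\log|\tau_lt_l^{-R}|\longrightarrow-\re w_l .
\]

The map $(v,c')\mapsto(v_\nu-\alpha_\nu(c'))_\nu$ is a linear isomorphism onto $\C^\cN$, and $\sigma_\nu$, $\tau_l$ and $t_l$ are holomorphic in $(v,c',w)$. By Lemma \ref{solve}, for large $K$ there are parameters, tending to $0$, at which
\[
\sigma_\nu=\sigma_\nu^0\quad\text{for all }\nu,\qquad \tau_lt_l^{-R}=\tau_l^0\quad\text{for all }l .
\]

\emph{The limit.} Take the corresponding oper on $X_s$, and change its marking by $R$ Dehn twists along each $\gamma_l$. The new marked oper has $\tau_l=\tau_l^0$ and $t_l\to t_l^0$. Equip it with frames over the segments which are asymptotic to $t$. By Proposition \ref{handles}, its flags satisfy condition (2) of Proposition \ref{converge}.

By Proposition \ref{crossing}, the transition at $\nu$ converges to the matrix \eqref{node} of determinant one with $\sigma_\nu=\sigma_\nu^0$ and $\delta_\nu=\delta_\nu^0e^{2\pi iv_\nu^0}$. This is within $O(\varepsilon)$ of the transition $g_\nu$ of $\rho$. The closing transition at $o_0$ is $\hol_\cL(C^+)(1+o(1))$. Since $C^+$ is homologous to $\sum\gamma_l$ in the complement of the nodes, it converges to $\prod t_l^0$. By Lemma \ref{shape}, this is the closing transition $t_C$ of $\rho$.

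Now let $\varepsilon\to0$, choosing $K$ sufficiently large for each $\varepsilon$. The resulting sequence of marked opers satisfies all the hypotheses of Proposition \ref{converge}, so its holonomy converges to $\rho\in\mathcal U$. The underlying curves $X_s$ converge to $X$.
\end{proof}

\textbf{Remark:} For $\G$ simple of rank at least two, Theorem \ref{main} shows that near any liftable representation there are both representations which are holonomies of opers and representations which are not. It does not decide which of the two a given representation is.

\end{document}
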